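# Localization, Sine Products and Ising Universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the exponential envelope of a localized Harper state is removed, the remaining fluctuations appear not to depend on the coupling. We prove a stronger form of this universality, valid for every analytic quasiperiodic potential. At each energy with positive Lyapunov exponent, the determinants of the chain reduce to products of $2\kappa$ sines, where $\kappa$ is Avila's acceleration. For all phases outside a set of Hausdorff dimension zero, the fluctuations of every such localized state are a local image of the zero mode of a critical Ising chain with this product as its field. The scaling ratios and positive multifractal exponents are those of the product. For $\kappa=1$ and non-resonant filling, the product depends on the filling alone. The same reduction shows that the anisotropy of a critical XY chain in an analytic field does not affect its dynamical exponent.

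**Keywords.** Harper equation, localization, quasiperiodic spin chains

The anisotropic XY chain in a transverse field is a system of free fermions [1]. In a uniform field it orders with the exponents of the two-dimensional Ising model, whatever its anisotropy. The Harper equation shows a similar insensitivity: Ketoja and Satija [2] found numerically that the fluctuations of its localized states have the same scaling at all supercritical couplings. Satija [3] linked the two facts by identifying the zero-energy fluctuations with the zero mode of a critical XY chain. She also found numerically that their positive moments have coupling-independent exponents, and she expected this picture to extend to other potentials.

In this paper we prove that it extends to all analytic one-frequency potentials, with no assumption of symmetry or large coupling. We first reduce the determinants of the chain to products of sines. We then derive an exact formula for the fluctuations and read off their scaling ratios and multifractal exponents. Lastly, we compare the gap of the critical XY chain with that of an explicit Ising chain.

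Earlier rigorous results are of two kinds. The first uses renormalization at the golden mean. Mestel, Osbaldestin and Winn [4] constructed the strong coupling fixed point. Koch [5] proved universal scaling for open sets of skew products with periodic rotation number and large Lyapunov exponent.

The second kind covers all positive Lyapunov exponents, but on the exponential scale. Jitomirskaya and Liu determined the Harper eigenfunctions up to factors $e^{o(n)}$ [6], and showed that the exponential rate of a product of two sines fixes the localization threshold [7]. For general analytic potentials, Han and Schlag [8] proved that a determinant of order $n$ has $2\kappa n+o(n)$ zeros near the real phases. Ge and Jitomirskaya [9] recently proved that a typical energy is an eigenvalue for exactly $2\kappa$ orbits of phases, with decay $e^{-\gamma|n|+o(n)}$. The fluctuations are precisely the factor $e^{o(n)}$ that these results leave undetermined.

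We consider the equation $H_x\psi=E\psi$, that is,
$$\psi_{n+1}+\psi_{n-1}+v(x+n\alpha)\psi_n=E\psi_n .\tag{1}$$
Here $v$ is nonconstant, real analytic and 1-periodic, and $E$ is real. Writing $\|\cdot\|$ for the distance to $\mathbb Z$, we assume
$$\|k\alpha\|\ge \frac{c}{k\log^a(k+1)}\qquad(k\ge1)\tag{2}$$
for some $c>0$ and $a>1$. This holds for the golden mean and for almost every $\alpha$. We write $\mathcal N$ for the filling, that is, the integrated density of states at $E$.

Let $P_n(z)$ be the determinant of $E-H_z$ on the sites $1,\dots,n$. The transfer matrix is
$$A_n(z)=\begin{pmatrix}P_n(z)&-P_{n-1}(z+\alpha)\\ P_{n-1}(z)&-P_{n-2}(z+\alpha)\end{pmatrix},\qquad \det A_n=1 .$$
Let $L(y)$ be its Lyapunov exponent on the line $\operatorname{Im}z=y$. **We assume throughout that $\gamma=L(0)>0$**, and put $p_n=e^{-n\gamma}P_n$. By Avila's theorem [10], there is $\rho_0>0$ such that
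$$L(y)=\gamma+2\pi\kappa|y|\qquad(|y|\le\rho_0).$$
The integer $\kappa\ge0$ is the acceleration, and it vanishes exactly when $E$ is outside the spectrum. For the Harper potential $2\lambda\cos2\pi x$ with $\lambda>1$, and for its small analytic perturbations, $\gamma>0$ and $\kappa=1$ on the whole spectrum [10].

The fluctuations $\eta_n=e^{\gamma n}\psi_n$ to the right of the origin satisfy
$$e^{-\gamma}\eta_{n+1}+e^{\gamma}\eta_{n-1}+\big(v(x+n\alpha)-E\big)\eta_n=0 .$$
As in [3], this is the zero-mode equation of the XY chain
$$\mathcal H=-\sum_n\Big[e^{-\gamma}\sigma^x_n\sigma^x_{n+1}+e^{\gamma}\sigma^y_n\sigma^y_{n+1}+\big(v(x+n\alpha)-E\big)\sigma^z_n\Big].\tag{3}$$
We shall compare it with the Ising chain
$$\mathcal H_I=-\sum_n\Big[\sigma^y_n\sigma^y_{n+1}+|h(x+n\alpha)|\,\sigma^z_n\Big],\qquad h(x)=\omega\prod_{j=1}^{2\kappa}2\sin\pi(x-\theta_j),\tag{4}$$
where the $\theta_j$ are real and $|\omega|=1$. This chain is critical, because $\int_0^1\log|h|=0$. Up to phase factors its zero mode is
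$$\xi_n=\frac1{S_n(x)},\qquad S_n(z)=\prod_{k=1}^n h(z+k\alpha).$$

Three orders of magnitude recur. Relative to a large parameter $N$, a quantity is

- *polynomial* if it is at most $N^C$;
- *moderate* if it is at most $\exp(\log^C N)$;
- *negligible* if it is at most $\exp(-N^\epsilon)$.

The constants $C,\epsilon>0$ may change from line to line. A moderate quantity times a negligible one is negligible, and replacing $N$ by a power of $N$ changes none of the classes.

The products $S_n$ obey the following standard bounds, with $M_n$ moderate in $n$:
$$|S_n(z)|\le M_n\quad\Big(|\operatorname{Im}z|\le \tfrac1n\Big),\qquad |S_n(x)|\ge M_n^{-1}\prod_j\min_{1\le k\le n}\|x+k\alpha-\theta_j\|\quad(x\in\mathbb R).\tag{5}$$
To obtain them, apply Koksma's inequality to $\max(\log|2\sin\pi z|,-3\log n)$. By (2), the discrepancy of the orbit is $O(\log^Cn/n)$, and the truncation affects at most one of its points.

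We call $\beta$ *non-resonant* if $1/\|\beta+k\alpha\|$ is moderate in $|k|$ as $|k|\to\infty$. This includes almost every number, all rationals, and all of $\alpha\mathbb Z+\mathbb Z$. We shall use the following fact.

($\star$) *Let $\beta_1,\dots,\beta_r$ have non-resonant differences. Suppose that for every large $N$ a fixed point $x$ is negligibly close to some $\beta_i+k\alpha$ with $k$ polynomial. Then $x\in\beta_i+\alpha\mathbb Z$ modulo 1 for some $i$.*

Indeed, the approximants at $N$ and $N+1$ differ by a negligible number of the form $\beta_i-\beta_{i'}+k\alpha$. They therefore coincide for large $N$.

Our basic result holds at every energy with $\gamma>0$.

**Theorem 1.** *There are a function $h$ of the form (4) and continuous periodic functions $a_l,b_l$, with $|a_l|+|b_l|\le Ce^{-l^\epsilon}$, such that uniformly in real $x$*
$$p_n(x)=\sum_{\substack{l,l'\ge0\\ l+l'\le n}}a_l(x)\,b_{l'}(x+n\alpha)\prod_{k=l+1}^{n-l'}h(x+k\alpha)+O\big(e^{-n^\epsilon}\big).\tag{6}$$
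*Each $\theta_j$ may be moved by any multiple of $\alpha$, at the cost of changing $\omega$, $a_l$ and $b_l$. If $\kappa=1$ and $2\mathcal N$ is non-resonant, one can take $\theta_1-\theta_2=\mathcal N$.*

The proof follows the zeros of $P_n$ as $n$ grows. The idea of comparing zeros of determinants on different intervals is due to Goldstein and Schlag [11]. A matching of phases between scales, similar to the one in Step 3, is used in [9].

*Step 1: zeros of neighbouring determinants pair up.* We need one analytic input from [11]; it is collected for complex phases in [8, Sec. 2.3]. After decreasing $\rho_0$, there is $\delta>0$ such that, for $|y|\le\rho_0$ and large $n$,
$$\sup_x\log|P_n(x+iy)|\le nL(y)+n^{1-\delta},\qquad \int_0^1\log|P_n(x+iy)|\,dx\ge nL(y)-n^{1-\delta}.\tag{7}$$

Put $r=n^{-\delta/2}$ and take $z_0$ with $y_0=\operatorname{Im}z_0\in[-\rho_0/2,\rho_0/2]$. By (7), some point within distance $r$ of $z_0$ has $\log|P_n|\ge nL(y_0)-2nr$. On the disc of radius $4r$ about that point, $\log|P_n|\le nL(y_0)+Cnr$.

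Jensen's formula gives $O(nr)$ zeros in the concentric disc of radius $2r$. Dividing them out and applying Harnack's inequality gives
$$\log|P_n(z_0)|\ge nL(y_0)-Cnr\big(1+\log^+(1/d)\big),$$
where $d$ is the distance from $z_0$ to the nearest zero. Hence
$$|P_n(z_0)|\ge e^{n\gamma/2}\qquad\text{whenever } d\ge \exp(-n^{\delta/4}).\tag{8}$$

Jensen's formula on discs of fixed size shows that $P_n$ has at most $Kn$ zeros in $|\operatorname{Im}z|\le\rho_0/2$ per period, for some integer $K$. By Borel–Cantelli, we can fix $\rho<\rho_0/4$ so that, for large $n$, no zero lies within $n^{-3}$ of the lines $|\operatorname{Im}z|=\rho$.

A *divisor* is a finite integer combination of points $[a]$ of $\mathbb C/\mathbb Z$. Its *mass* is the sum of the absolute values of its coefficients. Put $T[a]=[a-\alpha]$. Write $X\approx X'$ if $X-X'$ is a sum of polynomially many dipoles $[a]-[b]$ of negligible length $|a-b|$. Let $Z_n$ be the divisor of zeros of $P_n$ in $|\operatorname{Im}z|\le\rho$.

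With $R_n(z)=P_n(z)P_n(z+\alpha)$, the identity $\det A_{n+1}=1$ reads
$$P_{n+1}(z)P_{n-1}(z+\alpha)=R_n(z)-1 .\tag{9}$$
Surround each zero of $R_n$ by a disc of radius $\exp(-n^{\delta/4})$. The components of the union have negligible diameter, and $|R_n|\ge e^{n\gamma}$ outside them by (8). Rouché's theorem on each component gives, at scale $n$,
$$Z_{n+1}-Z_n\approx T(Z_n-Z_{n-1}).\tag{10}$$

*Step 2: approximate relations can be made exact.* Suppose we are given polynomially many relations
$$\sum_{w\in W}\phi_w(T)[w]\approx0,$$
with common constants. Here $W$ has polynomial size, and the $\phi_w$ are integer Laurent polynomials whose exponents and coefficients have polynomial size.

We claim that $W$ splits into classes, each with a root $c$, and that there are polynomial integers $k_w$ with $[w]\approx T^{k_w}[c]$ such that
$$\sum_{w\text{ in the class}}\phi_w(T)\,T^{k_w}=0$$
for every relation and every class. We call this operation *rounding*.

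To prove the claim, concatenate dipoles so that all their endpoints are among the points $T^i[w]$ that occur in the relations. Their lengths remain below a negligible number $\delta_N$. Join $w$ to $w'$ by an edge with label $k$ if $|w-w'+k\alpha|\le\delta_N$ and $|k|$ is at most twice the largest $|i|$ that occurs. The classes are the connected components of this graph.

Around a simple cycle, the labels add up to a polynomial integer $k$ with $\|k\alpha\|$ negligible. By (2), $k=0$. So there are integers $k_w$, vanishing at the roots, for which $k_w-k_{w'}$ is the label of each edge. The map $T^i[w]\mapsto(c,T^{i+k_w})$ takes equal values at any two occurring points within $\delta_N$ of each other. It therefore annihilates every dipole, which proves the claim.

For a divisor $X$ of polynomial mass on $W$, write $X_c=\sum_w X(w)T^{k_w}$, with the sum over the class of $c$. Then $X\approx\sum_cX_c[c]$, and $X\ge0$ implies that $X_c$ has nonnegative coefficients.

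*Step 3: the phases.* Put $M=(2K+2)N$ and round the relations (10) for $N<n<M$, with $W$ the set of zeros involved. In each class there is a Laurent polynomial $d_c$ with
$$Z_{n+1,c}-Z_{n,c}=T^{n+1}d_c\qquad(N\le n<M).$$
The integer $m_c=d_c(1)$ is nonnegative, since
$$0\le Z_{M,c}(1)\le KN+(M-N)m_c\quad\text{and}\quad M-N>KN.$$

Write $d_c=m_c+(1-T^{-1})g_c$ and $\Sigma_n=T(T^n-1)/(T-1)$. Then $Z_{n,c}-m_c\Sigma_n-T^ng_c$ does not depend on $n$. Summing over classes gives
$$Z_n\approx F_N+\Sigma_n\Theta_N+T^nG_N\qquad(N\le n\le M).\tag{11}$$
Here $\Theta_N=\sum_c m_c[c]\ge0$, and $F_N,G_N$ have polynomial mass.

Now compute $Z_{N+2}-Z_{N+1}$ from (11), first at scale $N$ and then at scale $N+1$. This gives
$$\Theta_N+(1-T^{-1})G_N\approx\Theta_{N+1}+(1-T^{-1})G_{N+1}.\tag{12}$$
Round (12) and set $T=1$. Each class contains equally many points of $\Theta_N$ and of $\Theta_{N+1}$. So these points can be matched up to negligible errors and polynomial multiples of $\alpha$.

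Such a shift of a point can be absorbed in $F_N$ and $G_N$, because $\Sigma_n(T^k-1)=(T^n-1)\Sigma_k$ for every integer $k$. The shifts accumulated up to scale $N$ are still polynomial. We may thus assume $\Theta_{N+1}\approx\Theta_N$, and then replace $\Theta_N$ by its limit $\Theta=\sum_j[\theta_j]$.

The limit is negligibly close to $\Theta_N$, so it lies in the open strip $|\operatorname{Im}z|<\rho$. The same identity for $\Sigma_n$ allows any fixed shift of each $\theta_j$ by a multiple of $\alpha$.

Equation (12) now says $(1-T^{-1})(G_{N+1}-G_N)\approx0$. Laurent polynomials have no zero divisors, so rounding gives $G_{N+1}\approx G_N$. By (11), also $F_{N+1}\approx F_N$. Consequently, for every fixed $B$,
$$Z_n\approx F_N+\Sigma_n\Theta+T^nG_N\qquad(N\le n\le N^B).\tag{13}$$

*Step 4: the poles.* Choose an integer $A$ such that $J=J_N=N^A$ exceeds $N$ plus the masses of $F_N$ and $G_N$. Round (13) for $N\le n\le J$.

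Given a class and a monomial $T^i$, some $n$ in this range makes the coefficient of $T^i$ in $T^nG_{N,c}$ vanish. For that $n$, the coefficient of $T^i$ in $F_{N,c}+\Sigma_n\Theta_c$ equals its coefficient in $Z_{n,c}$, and so is nonnegative. It stays nonnegative when $\Sigma_n$ is enlarged to $\Sigma_J$. The same argument applies to $G_N$ after multiplying (13) by $T^{-n}$.

After changing $F_N$ and $G_N$ by negligible dipoles, we therefore have
$$F_N+\Sigma_J\Theta\ge0,\qquad G_N+T^{-J}\Sigma_J\Theta\ge0 .\tag{14}$$

*Step 5: factorization.* Put $\Pi_X(z)=\prod_a(1-e^{2\pi i(z-a)})^{X(a)}$, so that $\Pi_{TX}(z)=\Pi_X(z+\alpha)$. A dipole contributes a factor $1+O(|a-b|/|z-b|)$.

The function $U_n=P_n/\Pi_{Z_n}$ is holomorphic and has no zeros in $|\operatorname{Im}z|\le\rho$. By (8)–(10), on the boundary of this strip,
$$\frac{U_{n+1}(z)\,U_{n-1}(z+\alpha)}{U_n(z)\,U_n(z+\alpha)}=1+\text{negligible}.$$
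By the maximum principle this holds throughout the strip. Hence $U_{n+1}(z)/U_n(z+\alpha)$ converges, with negligible error, to a zero-free holomorphic function $w(z)$.

Define $V_n$ by $U_n(z)=V_n(z+n\alpha)\prod_{k=0}^{n-1}w(z+k\alpha)$. Then $V_{n+1}/V_n=1+\text{negligible}$, so $V_n$ also has a zero-free limit $V$. By (2) and Fourier expansion of a logarithm,
$$w(z)=w_0\,e^{2\pi is(z+\alpha)}\,\frac{u(z)}{u(z+\alpha)},$$
where $w_0$ is a constant, $s$ is an integer, and $u$ is holomorphic and zero-free in the open strip. Set
$$\mu=w_0e^{2\pi isz}\,\Pi_\Theta,\qquad f_N=u\,\Pi_{F_N},\qquad g_N=(V/u)\,\Pi_{G_N}.$$

Work in any slightly smaller strip. We say that an estimate holds *generically* if there is a set of polynomial size such that, for each fixed $D$, it holds at distance at least $N^{-D}$ from that set. By (13), generically,
$$P_n(z)=f_N(z)\,g_N(z+n\alpha)\prod_{k=1}^n\mu(z+k\alpha)\,\big(1+\text{negligible}\big)\qquad(N\le n\le N^B).\tag{15}$$
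Likewise $f_{N+1}/f_N$ and $g_{N+1}/g_N$ are generically $1+\text{negligible}$.

Moreover,
$$|f_N|^{\pm1}\ \text{and}\ |g_N|^{\pm1}\ \text{are generically moderate.}\tag{16}$$
To see this, put $N_1=\lceil\log^{2/\epsilon}N\rceil$ and write $f_N=f_{N_1}\prod_{N_1\le n<N}f_{n+1}/f_n$. Each ratio is $1+O(N^Ce^{-\log^2N})$. Also $|f_{N_1}|^{\pm1}\le(CN^D)^{N_1^C}$, which is moderate. The argument for $g_N$ is identical.

By (7), $n^{-1}\log|P_n|$ converges in measure to $L(y)$ on each horizontal line. Comparing with (15), (16) and the ergodic theorem gives, for $|y|<\rho$,
$$\gamma+2\pi\kappa|y|=\int_0^1\log|\mu(x+iy)|\,dx=\log|w_0|-2\pi sy+2\pi\sum_j(\operatorname{Im}\theta_j-y)_+ .$$
So there are exactly $2\kappa$ phases, all real, and $s=-\kappa$, $|w_0|=e^\gamma$. Thus $\mu=e^\gamma h$ with $h$ of the form (4).

*Step 6: removing the exceptional points.* Suppose a function is holomorphic and generically negligible in $|\operatorname{Im}z|\le N^{-B}$. Then it is negligible on the whole real axis. Indeed, for large $D$, every real point is the centre of a circle of radius less than $N^{-B}$ that avoids all the excluded discs, and the maximum principle applies.

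By (14), the function $(f_N-f_{N-1})S_{J_N}$ is holomorphic. By (5) and (16), it is generically negligible in $|\operatorname{Im}z|\le1/J_N$. So it is negligible on the real axis, and we call it $a_{J_N}$. At a large initial scale $N_0$, put $a_{J_{N_0}}=f_{N_0}S_{J_{N_0}}$, and let all other $a_l$ vanish. Treating $g_N$ in the same way, we obtain
$$f_N(z)=\sum_{l\le J_N}\frac{a_l(z)}{S_l(z)},\qquad g_N(z)=\sum_{l\le J_N}\frac{b_l(z)}{S_l(z-l\alpha)},\tag{17}$$
with the bounds stated in the theorem.

For $2J_N\le n\le N^B$, the product $f_N(z)g_N(z+n\alpha)S_n(z)$ is holomorphic, again by (14). Applying the same principle to (15) gives, for all real $x$,
$$p_n(x)=f_N(x)\,g_N(x+n\alpha)\,S_n(x)+\text{negligible}.\tag{18}$$
Given $n$, take the largest $N$ with $2J_N\le n$ and insert (17). This yields (6), since by (5) the terms with $l>J_N$ or $l'>J_N$ have a negligible sum.

*Step 7: the filling.* For real $x$, let $\nu_n(x)$ count the eigenvalues below $E$ of $H_x$ on the sites $1,\dots,n$. Let $Y_n$ be the divisor of jumps of $\nu_n$. The eigenvalues are simple and analytic in $x$. Hence, at each real point, $|Y_n|\le Z_n$ and $Y_n\equiv Z_n \pmod 2$.

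By interlacing, $\chi_n=\nu_{n+1}-\nu_n$ equals 1 where $P_{n+1}/P_n>0$ and 0 where $P_{n+1}/P_n<0$. By (9), $\chi_n(x)=\chi_{n-1}(x+\alpha)$ outside the discs of Step 1. It follows that $Y_n$ also satisfies (10), and that $\int_0^1\chi_n$ converges with negligible error. The limit is $\lim n^{-1}\int_0^1\nu_n=\mathcal N$.

Repeat the rounding that led to (11), with the relations for $Y_n$ included. The increment $e_c=Y_{n+1,c}(1)-Y_{n,c}(1)$ is independent of $n$, and $\sum_ce_c=0$. The inequality $|Y_{M,c}(1)|\le Z_{M,c}(1)$ gives $(M-N)(|e_c|-m_c)\le2KN$, so $|e_c|\le m_c$.

Modulo 1, the integral of an integer-valued step function is minus the sum of its jumps times their positions. Hence, for a polynomial $k$,
$$\mathcal N\equiv-\sum_ce_c\operatorname{Re}c+k\alpha+\text{negligible}\pmod1 .$$

Complex conjugation permutes the classes. A self-conjugate class has $e_c\equiv m_c\pmod 2$. Any other class contains no real point, so it has $e_c=0$. When $\sum_c m_c=2$, this leaves three cases:

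1. There are two self-conjugate classes with $m_c=1$, and their $e_c$ are $+1$ and $-1$.
2. There is one class with $m_c=2$, and all $e_c$ vanish.
3. There are two mutually conjugate classes with $m_c=1$, and all $e_c$ vanish.

By the comparison in Step 3, the roots of these classes agree with $\theta_1,\theta_2$ up to polynomial shifts and negligible errors. In cases 2 and 3, both $\theta_1-\theta_2$ and $\mathcal N$ are then negligibly close to polynomial multiples of $\alpha$. In every case, $\theta_1-\theta_2$ is negligibly close to $\pm\mathcal N+k\alpha$ with $k$ polynomial.

If $2\mathcal N$ is non-resonant, ($\star$) gives $\theta_1-\theta_2\in\pm\mathcal N+\alpha\mathbb Z$. Relabelling and shifting the phases completes the proof. ∎

A related correspondence between the filling and the rotation numbers of the dual operator appears in [12].

We now turn from determinants to wave functions. Call $x$ *admissible* if $h(x+k\alpha)\ne0$ for all $k\ge1$ and $1/|h(x+k\alpha)|$ is moderate in $k$. Almost every $x$ is admissible. For such $x$, (5) shows that $\xi_n$ is moderate in $n$, so the series $f=\sum_l a_l/S_l$ converges at $x,x+\alpha,x+2\alpha,\dots$

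**Theorem 2.** *(a) Let $x$ be admissible. The solutions of (1) that are polynomially bounded as $n\to+\infty$ are the multiples of one nonzero solution, whose fluctuations are*
$$\eta_n=e^{\gamma n}\psi_n=f(x+n\alpha)\,\xi_n=\sum_{l\ge0}a_l(x+n\alpha)\,\xi_{n+l}\qquad(n\ge0).\tag{19}$$
*The mirror statement, with $b_l$ in place of $a_l$, holds as $n\to-\infty$.*

*(b) Suppose all differences $\theta_i-\theta_j$ are non-resonant. Then $E$ is an eigenvalue of $H_x$ if and only if $x\in\theta_j+\alpha\mathbb Z$ for some $j$. In that case, moving the phases on the orbit of $x$ to $x$ itself makes $x$ admissible in both directions, so (a) describes the eigenfunction.*

*(c) For all $x$ outside a set of Hausdorff dimension zero, the hypothesis of (b) holds at every eigenvalue of $H_x$ with $\gamma>0$.*

*Proof.* (a) Insert (15) into the recursion
$$P_n(z)=(E-v(z+\alpha))P_{n-1}(z+\alpha)-P_{n-2}(z+2\alpha)$$
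with $n=N+2$. It shows that
$$f_N(z)-\frac{E-v(z+\alpha)}{e^{\gamma}S_1(z)}\,f_N(z+\alpha)+\frac{f_N(z+2\alpha)}{e^{2\gamma}S_2(z)}$$
is generically negligible. After multiplication by $S_{J_N+2}$ it is holomorphic, and so it is negligible on the real axis by Step 6. At the admissible point $z=x+n\alpha$ we can divide by $S_{J_N+2}$ again and let $N\to\infty$. The resulting identity says that (19) solves (1).

To see that this solution is nonzero, note that by (2) there is a polynomial $n$ for which $x+n\alpha$ avoids the discs excluded in (16). At that point $1/|f_N|$ is moderate, while $f-f_N$ is negligible. So $f(x+n\alpha)\ne0$.

The solution decays exponentially. Its Wronskian with any polynomially bounded solution therefore tends to zero, so the two are proportional. The mirror statement follows in the same way from the recursion at the other end of the determinant.

(b) Let $\psi$ be an eigenfunction of $H_x$. Translating if necessary, assume $\psi_0\neq0$. With $x'=x-(n+1)\alpha$, Cramer's rule gives
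$$P_{2n+1}(x')\,\psi_0=P_n(x)\,\psi_{-n-1}+P_n(x')\,\psi_{n+1}.$$
Since $p_n$ is moderate by (6), $p_{2n+1}(x')$ is negligible in $n$.

Choose a polynomial $n\ge J_N$ such that $x'$ and $x+n\alpha$ both avoid the discs excluded in (16). Then (18) shows that $S_{2n+1}(x')$ is negligible. By (5),
$$x\ \text{is negligibly close to some }\theta_j+k\alpha\ \text{with }k\text{ polynomial}.\tag{20}$$
This conclusion needs no assumption on the phases. Under the hypothesis of (b), ($\star$) turns it into $x\in\theta_j+\alpha\mathbb Z$.

Conversely, let $x$ lie on such an orbit, and move the phases as stated. Part (a) gives one solution decaying to the right and one decaying to the left, each at rate $e^{-\gamma|n|}$ up to a moderate factor.

Suppose they are independent. By constancy of the Wronskian, the second has size at least $e^{n\gamma}/\text{moderate}$ at the sites $n,n+1$. Hence $e^{-2n\gamma}\|A_{2n}(x-n\alpha)\|\ge1/\text{moderate}$. But (6) makes this quantity negligible: each term either contains the factor $h(x)=0$ or has $\max(l,l')\ge n-2$. So the two solutions are proportional, and $E$ is an eigenvalue.

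(c) Here we use Theorems 1.1–1.3 of Ge and Jitomirskaya [9]. They provide a set $\mathcal E$ of energies with two properties.

- Every spectral energy outside $\mathcal E$ with $\gamma>0$ is an eigenvalue at $2\kappa$ phases $\vartheta_i$, and these satisfy $\|\vartheta_i-\vartheta_{i'}-k\alpha\|\ge c(1+|k|)^{-b}$ for $i\ne i'$ and all $k$.
- For $x$ outside a set of Hausdorff dimension zero, the spectrum of $H_x$ in $\{\gamma>0\}$ is pure point and no eigenvalue lies in $\mathcal E$.

Apply (20) to each $\vartheta_i$. By the separation of the $\vartheta_i$, different $i$ require different $j$ once $N$ is large. There are $2\kappa$ indices of each kind, so every $\theta_j$ is negligibly close to some $\vartheta_i+k\alpha$ with $k$ polynomial. By ($\star$), each $\theta_j$ lies on one of the orbits $\vartheta_i+\alpha\mathbb Z$. Their differences are therefore non-resonant. ∎

In (19), the potential enters only through the phases and the rapidly decaying coefficients $a_l$. We next show that these coefficients drop out of the scaling laws. Let $Q_m$ be the denominators of the convergents of $\alpha$; at the golden mean they are the Fibonacci numbers.

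**Theorem 3.** *Let $x$ be admissible and let $\eta$ be given by (19).*

*(a) For every fixed $n\ge0$, $\ \eta_{n+Q_m}/\xi_{Q_m}\to\eta_n$ as $m\to\infty$.*

*(b) For every $q>0$, the two sequences*
$$\frac{\log\sum_{n=0}^N|\eta_n|^{2q}}{\log N}\qquad\text{and}\qquad\frac{\log\sum_{n=0}^N|\xi_n|^{2q}}{\log N}$$
*have the same upper limit and the same lower limit.*

*Proof.* (a) Write $Q=Q_m$, so that $\|Q\alpha\|\le1/Q$. We have $\xi_{n+Q}/\xi_Q=1/S_n(x+Q\alpha)\to\xi_n$. It remains to show that $f(x+(n+Q)\alpha)\to f(x+n\alpha)$.

Each term of the series converges. By dominated convergence, it suffices to bound $1/|S_l(x+(n+Q)\alpha)|$ by a quantity that is moderate in $l$ and independent of $Q$. There are two cases.

If all the distances $\|x+(n+k)\alpha-\theta_j\|$ with $1\le k\le l$ exceed $2/Q$, the shift by $Q\alpha$ at most halves them, and (5) gives the bound. Otherwise, admissibility shows that $Q$ is itself moderate in $l$. The quantity to be bounded equals $|\xi_{n+Q+l}S_{n+Q}(x)|$, which is moderate in $Q+l$ and hence in $l$.

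(b) From (19), and from (6) applied at $x$ and $x+\alpha$,
$$|\eta_n|\le C\sum_{l\ge0}e^{-l^\epsilon}|\xi_{n+l}|,\qquad e^{-n\gamma}\|A_n(x)\|\le C\sum_{l=0}^ne^{-l^\epsilon}|S_{n-l}(x)| .\tag{21}$$
The first bound gives $|\eta_n|^{2q}\le C\sum_le^{-ql^\epsilon}|\xi_{n+l}|^{2q}$.

For a lower bound, let $t=\lceil\log^{C'}N\rceil$ with $C'$ large. Any quantity that is moderate in $t$ is at most $N^{o(1)}$. Use the second bound in (21) at $n+t$, where $n\le N$. By (5), the terms with $l\le t$ contribute at most $N^{o(1)}|S_n|$. The remaining terms add up to at most $e^{-t^\epsilon/2}$ times a moderate quantity, which is less than $|S_n|$ when $C'$ is large.

Since $\det A_{n+t}=1$, no solution can shrink by more than the factor $\|A_{n+t}\|$. Therefore
$$|\eta_{n+t}|+|\eta_{n+t+1}|\ge N^{-o(1)}|\xi_n|\qquad(0\le n\le N).$$
Summing the upper and lower bounds gives
$$N^{-o(1)}\sum_{n\le N/2}|\xi_n|^{2q}\le\sum_{n\le N}|\eta_n|^{2q}\le C\sum_{n\le2N}|\xi_n|^{2q},$$
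which proves (b). ∎

The case $\kappa=1$ is completely explicit. If $2\mathcal N$ is non-resonant, Theorems 1 and 2 show that every eigenfunction at energy $E$ is governed by
$$|\xi_n|=\prod_{k=1}^n\frac1{\big|4\sin(\pi k\alpha)\,\sin\pi(k\alpha\pm\mathcal N)\big|}.\tag{22}$$
The sign distinguishes the two orbits of phases, and $\mathcal N$ is replaced by 0 if it belongs to $\alpha\mathbb Z+\mathbb Z$. Neither the coupling nor the shape of the potential appears in (22). Two cases connect with the earlier numerical work.

- At the centre of the Harper spectrum, $\mathcal N=1/2$ and $|\xi_n|=\prod_{k\le n}|2\sin2\pi k\alpha|^{-1}$ for every $\lambda>1$. Theorem 3 then proves the independence of $\lambda$ reported in [3], both for the limiting amplitudes at the Fibonacci sites and for the exponents of the positive moments.
- At a gap edge, $\mathcal N\in\alpha\mathbb Z+\mathbb Z$ by gap labelling, and $|\xi_n|$ is the inverse square of Sudler's product $\prod_{k\le n}|2\sin\pi k\alpha|$. At the golden mean this product converges along the Fibonacci numbers to $2.407\ldots$ [13].

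In the second case it follows that, whenever $\eta_n\neq0$,
$$\left|\frac{\eta_{n+Q_m}}{\eta_n}\right|\longrightarrow(2.407\ldots)^{-2}\approx0.1726 .$$
This is the number found in [2] for the Harper band edge. It holds at every gap edge of every analytic potential at which $\gamma>0$ and $\kappa=1$.

We come back, finally, to the spin chains. Let $\Delta_N$ and $\Delta^I_N$ be the gaps between the two lowest levels of (3) and (4) on $N$ sites with open ends.

**Theorem 4.** *Let $h$ be as in Theorem 1, and let $x$ be uniformly distributed on $[0,1]$. Then*
$$\frac{\log(\Delta_N/\Delta_N^I)}{\log N}\to0\quad\text{in probability}.$$
*In particular, if either chain has a dynamical exponent $z$, in the sense that $-\log(\text{gap})/\log N\to z$ in probability, then so does the other, with the same value.*

*Proof.* By the Jordan–Wigner transformation [1], $\Delta_N=2/\|\mathsf B^{-1}\|$, where $\mathsf B$ is the $N\times N$ matrix with entries $e^{\gamma(m-n)}(H_x-E)_{nm}$.

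Write $p_{[i,j]}$ and $S_{[i,j]}$ for $p$ and $S$ on the sites $i,\dots,j$, with value 1 on an empty interval. Define upper triangular matrices by
$$\mathsf K_{nm}=\left|\frac{p_{[1,n-1]}\,p_{[m+1,N]}}{p_N}\right|,\qquad \mathsf K^I_{nm}=\left|\frac{S_{[1,n-1]}\,S_{[m+1,N]}}{S_N}\right|\qquad(n\le m).$$

By Cramer's rule, the upper triangle of $\mathsf B^{-1}$ is $e^{-\gamma}\mathsf K$, up to signs of rows and columns. Its lower triangle is dominated entrywise by the transpose of $\mathsf K$. Taking the triangular part of a matrix increases its norm by at most a factor $O(\log N)$. So $\|\mathsf B^{-1}\|$ and $\|\mathsf K\|$ agree up to such a factor. For the Ising chain the matrix is bidiagonal, and $\Delta^I_N=2/\|\mathsf K^I\|$ exactly.

By Step 5 and Borel–Cantelli, $f_N$ and $g_N$ converge almost everywhere to finite nonzero limits $f$ and $g$. After discarding a set of $x$ of arbitrarily small measure, we may therefore assume the following, with constants independent of $x$ and $N$:

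- $x$ is admissible, and $|f(x)|$ is bounded below;
- the mirror conditions hold at $x+N\alpha$;
- $|p_N/S_N|$ is bounded above and below, by (15).

The second bound in (21) and its mirror image give
$$\mathsf K_{nm}\le C\sum_{l,l'\ge0}e^{-l^\epsilon-l'^\epsilon}\,\mathsf K^I_{n-l,\,m+l'},$$
where entries outside the matrix are zero. Hence $\|\mathsf K\|\le C\|\mathsf K^I\|$.

For the converse we use the Wronskian identity
$$p_n\eta_n-e^{-2\gamma}p_{n-1}\eta_{n+1}=f(x).$$
Take $t$ as in the proof of Theorem 3. The first bound in (21), split in the same way, gives $|\eta_{n-t}|+|\eta_{n-t+1}|\le N^{o(1)}|\xi_n|$ for $t\le n\le N$. It follows that
$$|S_n|\le N^{o(1)}\sum_{l\le\min(n,\,t+1)}|p_{n-l}| .$$
For $n<t$ this inequality follows from (5) and $p_0=1$. Together with its mirror image, it bounds $\mathsf K^I$ entrywise by $N^{o(1)}$ times a sum of $(t+2)^2$ translates of $\mathsf K$. Hence $\|\mathsf K^I\|\le N^{o(1)}\|\mathsf K\|$. ∎

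For the chain of [3], with field $2\lambda\cos2\pi x$ and $\gamma=\log\lambda$, the comparison field is a translate of $|2\cos2\pi x|$ for every $\lambda>1$. The anisotropy is thus irrelevant for the gap as well as for the zero mode.

The Ising chain that appears is the uniform one, with Onsager's $z=1$, when $\kappa=0$. For $\kappa\ge1$ its field has zeros. Crowley, Chandran and Laumann [14] have argued that such chains form a separate critical class with $z>1$. Theorem 4 transfers the value of $z$ between the two chains but does not compute it.

In summary, the subexponential structure of a localized state in an analytic quasiperiodic potential is carried by the frequency and $2\kappa$ phases. For $\kappa=1$ these give the Harper product at the same filling, so the universality observed in [2, 3] is independent of the potential as well as of the coupling. We have not treated negative moments, eigenfunctions at energies whose phases resonate with each other, or the random potentials also proposed in [3].
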